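\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}

\title[Energy and spectral genus]{The energy and the spectral genus of harmonic tori.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ct}{\mathbb{C}^\times}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caE}{\mathcal{E}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caP}{\mathcal{P}}
\newcommand{\caR}{\mathcal{R}}
\newcommand{\caZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Spec}{\mathrm{Spec}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\rk}{rk}
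\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that the energy of a harmonic torus in any compact Lie group or compact symmetric space grows at least quadratically with its spectral genus, uniformly in the conformal class. Examples in every $SU(n)$ show that the exponent is correct. The same estimate bounds the nullity of a harmonic torus by the square root of its energy, provided the pulled back tangent bundle is semistable.
\end{abstract}

\maketitle

\section{Introduction.}

A harmonic map of a $2$-torus into a compact Lie group or symmetric space has a spectral curve. In the cases where the theory is complete, the map is recovered from a linear flow on the Jacobian of that curve \cite{Hit,PinS,BFPP,McI}. The genus $g$ of the curve measures how complicated this description is, and a question going back to Hitchin asks what it says about the geometry of the map. McIntosh \& Romon \cite{McIR} expressed the area of a Hamiltonian stationary Lagrangian (HSL) torus in $\R^4$ in terms of its spectral data. They named the dependence of energy on spectral genus as the main outstanding problem for integrable surfaces in general.

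Ferus, Leschke, Pedit \& Pinkall \cite{FLPP} proved that the energy is bounded below by a quadratic function of $g$ for harmonic tori in $S^2$, and hence for constant mean curvature tori in $\R^3$ and minimal tori in $S^3$. Their tool is the Pl\"ucker formula for quaternionic line bundles, and it is tied to hyperelliptic spectral curves. For minimal Lagrangian tori in $\CP^2$, Haskins \cite{Has} obtained a linear bound by counting eigenfunctions, and conjectured quadratic growth. Counting Jacobi fields in the usual way cannot give more than a linear bound, because the Jacobi operator of a harmonic torus can have a kernel whose dimension is proportional to the energy. Holomorphic maps to $S^2$ are an example.

We show that the quadratic law holds for all of these targets at once. Give $U(n)$ the metric $|X|^2=\tr XX^*$ and write $E(\varphi)=\frac12\int|d\varphi|^2$. The spectral genus $g(\varphi)$ is the arithmetic genus of the curve defined by the polynomial Killing fields (see \S\ref{sec:pkf}), so singularities are counted.

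\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every harmonic map $\varphi$ from a $2$-torus into $U(n)$ satisfies
\[
g(\varphi)\leq C\,n^{3/2}\,(E(\varphi)+n)^{1/2}.
\]
For harmonic tori in a symmetric space $Y$ of compact type, $g(\varphi)\leq C_Y(1+E(\varphi))^{1/2}$.
\end{thm}

There is no assumption on the conformal class, on the rank of the target, or on the type of the map. In particular the theorem bounds the area of minimal tori in all spheres, projective spaces and Grassmannians. The proof applies to unitary loops of flat connexions of any order, so it also covers HSL tori in compact Hermitian symmetric surfaces (remark \ref{rem:hsl}). The exponent cannot be improved in any rank.

\begin{thm}\label{thm:examples}
For all $n\geq2$, $k\geq1$ and $\delta>0$ there is a harmonic torus in $SU(n)$ whose spectral curve is a smooth connected $n$-sheeted cover of $\CP^1$, with
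\[
g=(n-1)(2nk-1),\qquad |E-4\pi n(n-1)k(k+1)|<\delta .
\]
Thus $E\sim\pi g^2/n(n-1)$ as $k\to\infty$.
\end{thm}

So for each $n$ the infimum of the energy, over tori of spectral genus at least $g$, has order exactly $g^2$. We do not determine the best constant. We expect it to be the one in theorem \ref{thm:examples}.

The third result makes no mention of spectral curves. Let $\nul(\varphi)$ be the dimension of the space of Jacobi fields along $\varphi$. General upper bounds for the index and nullity of minimal surfaces are linear in the area (see e.g.\ \cite{EjiM}).

\begin{thm}\label{thm:nullity}
Let $\varphi$ be a harmonic torus in $U(n)$ whose pulled back complexified tangent bundle is semistable. Then
\[
\nul(\varphi)\leq C\,n^{3/2}\,(E(\varphi)+n)^{1/2},
\]
and this order is optimal in both $n$ and $E$. For a symmetric space $G/K$ of compact type, with the Killing metric, the same hypothesis gives
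\[
\nul(\varphi)\leq C\big((E(\varphi)\dim G)^{1/2}+\dim G\big).
\]
\end{thm}

Here the holomorphic structure is that of the Levi-Civita connexion. The hypothesis holds, for example, when $\varphi^{-1}\varphi_z$ has distinct eigenvalues (remark \ref{rem:semistable}).

The proof has two steps. The half of the spectral curve over the unit disc maps holomorphically to the dual torus, and in \S\ref{sec:area} we show that the area of this map is bounded by the energy, with equality in the semistable case. This is a global form of the residue formulae of Hitchin \cite{Hit} and Grinevich \& Schmidt \cite{GriS}, and is akin to Quillen's curvature formula \cite{Qui}. Next, in the adjoint representation the branch points and singularities of the spectral curve all have trivial multipliers. So the genus is bounded by the multiplicity of a single point on a holomorphic curve in $(\Ct)^2$. In \S\ref{sec:count} we bound that multiplicity by the square root of the area, using a test function with a logarithmic pole. The model for this is Demailly's treatment of Seshadri constants \cite{Dem}. An algebraic precedent is the quadratic genus bound of Treibich \& Verdier \cite{TreV} for elliptic solitons. Both steps use unitarity, and we prove nothing for non-compact groups, such as the one governing Willmore tori.

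\section{Loops of flat connexions.}

Write the torus as $M=\C/\Gamma$ with $\Gamma=\Z+\tau\Z$, $|\tau|\geq1$ and $|\Re\tau|\leq\frac12$. Then $T=\Im\tau$ satisfies
\begin{equation}\label{eq:T}
T\geq\sqrt3/2,\qquad |\tau|^2\leq\tfrac43T^2 .
\end{equation}
Integrals over $M$ use Lebesgue measure, and $C$ denotes absolute constants unless we say otherwise.

A \emph{unitary loop} of rank $N$ and order $\nu$ is a Hermitian bundle $V$ of rank $N$ over $M$, with a unitary connexion $\nabla$ and endomorphisms $\Phi_1,\ldots,\Phi_\nu$, such that
\[
\nabla^\lambda=\nabla+\sum_{j=1}^\nu(\lambda^{-j}\Phi_j\,dz-\lambda^j\Phi_j^*\,d\bar z)
\]
is flat for all $\lambda\in\Ct$. We trivialise $V$ unitarily and write $\nabla^\lambda=d+\alpha_\lambda$. The \emph{energy} of the loop is
\[
\caE(V)=\sum_{j=1}^\nu j\int_M\tr\Phi_j\Phi_j^* .
\]
The loop is \emph{semistable} if the holomorphic bundle $(V,\nabla_{\bar z})$ is. By Atiyah's classification \cite{Ati}, this holds exactly when a generic twist of $V$ by a line bundle of degree zero has no holomorphic sections. Otherwise every such twist has one. The dual $V^*$ and $\End V$ are again unitary loops, and
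\begin{equation}\label{eq:End}
\caE(\End V)\leq 2N\caE(V).
\end{equation}

A harmonic map $\varphi:M\to U(n)$ gives the loop \cite{Uhl}
\begin{equation}\label{eq:uhl}
\alpha_\lambda=\tfrac12(1-\lambda^{-1})\varphi^{-1}\varphi_z\,dz+\tfrac12(1-\lambda)\varphi^{-1}\varphi_{\bar z}\,d\bar z,
\qquad E(\varphi)=8\caE .
\end{equation}
A harmonic map to $G/K$, with Cartan decomposition $\fg=\fk\oplus\fp$, gives a loop of order one in any fixed unitary representation of $G$. Here $\nabla$ is the canonical connexion and $\Phi_1$ is the action of $\varphi_z\in\fp^\C$ \cite{BFPP}. Its energy is at most a constant multiple of $E(\varphi)$. For the adjoint representation and the Killing metric it is $E(\varphi)/2$.

\subsection{The multiplier curve.}
For $\lambda\in\Ct$ consider parallel sections over $\C$ with
\[
\psi(z+1)=e^{2\pi ip}\psi(z),\qquad\psi(z+\tau)=e^{2\pi iq}\psi(z).
\]
The multipliers are the joint eigenvalues of the two holonomy matrices $A_\lambda,B_\lambda$. These are unitary on the unit circle, so they are simultaneously diagonalisable for all $\lambda$ outside a discrete set. The triples $(\lambda,p,q)$ form an analytic curve in $\Ct\times(\C/\Z)^2$. Normalise it and repeat each component according to its multiplicity. The result is an $N$-sheeted branched cover $\Sigma^\circ\to\Ct$ with the real involution $(\lambda,p,q)\mapsto(\bar\lambda^{-1},\bar p,\bar q)$. Put
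\[
\eta=q-\tau p,\qquad \vartheta=2\pi ip+\pi\eta/T .
\]
The function $\eta$ is well defined with values in $\C/\Gamma$, which here plays the part of the dual torus.

The operators $D'=\lambda^\nu\nabla^\lambda_z$ and $D''=\nabla^\lambda_{\bar z}$ commute and are polynomial in $\lambda$. For any lifts of $p,q$ to $\C$, the section $u=e^{-\vartheta z+\pi\eta\bar z/T}\psi$ is periodic, and
\begin{equation}\label{eq:joint}
D'u=-\lambda^\nu\vartheta\,u,\qquad D''u=(\pi\eta/T)\,u .
\end{equation}
For $\lambda\neq0$ every joint eigenvector arises in this way. Moreover the numbers $\pi\eta/T$ make up the whole spectrum of $D''$, because a flat bundle on $M$ is an iterated extension of flat line bundles.

We will use the following standard fact. The kernels of a holomorphic one-parameter family of elliptic operators on $M$ are, outside a discrete set, the fibres of a holomorphic subbundle of the trivial bundle with fibre $C^\infty(M,V)$. This follows by a local reduction to a matrix.

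\begin{lem}\label{lem:curve}
$\Sigma^\circ$ is completed by finitely many points to a compact Riemann surface $\Sigma$. The function $\lambda$ is unbranched over the unit circle, and $p,q$ are real there. On $\Sigma_+=\{|\lambda|\leq1\}$ the map $\eta$ is holomorphic, and $p$ is meromorphic with poles of total order $r\leq\nu N$.
\end{lem}
\begin{proof}
The operators $D''-\pi\eta/T$ form a holomorphic Fredholm family of index zero over $\C^2$. They fail to be invertible along an analytic curve, which descends to $\C\times\C/\Gamma$. Discard the component $\{\lambda=0\}$ if it occurs. What remains is finite over the $\lambda$-plane, so near $\lambda=0$ it consists of finitely many branches. On the kernel bundle along each branch, $D'$ acts by a holomorphic matrix. By \eqref{eq:joint}, all values of $\eta$ and $\lambda^\nu\vartheta$ near $\lambda=0$ are therefore given by finitely many convergent Puiseux series without poles. This proves the assertions at $\lambda=0$, and the real involution deals with $\lambda=\infty$.

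On the unit circle $p,q$ are real by unitarity. Near a point over the circle write $\lambda=\lambda_0\exp(it^e)$. Then $p,q$ are real whenever $t^e$ is real, so they are power series in $t^e$. Hence $e=1$.
\end{proof}

A \emph{resonance} is a point of $\Sigma_+$ at which $p$ and $q$ are holomorphic and vanish in $\C/\Z$. We ignore components on which both vanish identically. The \emph{resonance number} is
\[
m(V)=\sum_{\text{resonances }x}\min(\ord_xp,\ord_xq).
\]
The contribution from the points over $\lambda_0$ can also be computed as a sum over the Puiseux branches at $\lambda_0$, with $\ord(\lambda-\lambda_0)=1$. Clearly $m(V^*)=m(V)$.

\section{Polynomial Killing fields and the spectral curve.}\label{sec:pkf}

Take the kernel bundle of $D''$, and inside it the kernel bundle of $D'$. Do the same near $\lambda=\infty$. This gives a holomorphic vector bundle $\caP(V)$ over $\CP^1$, whose local sections are the holomorphic families of periodic parallel sections of $V$.

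Now let $V$ have rank $n$. A polynomial Killing field is a Laurent polynomial $\xi_\lambda$ of endomorphisms satisfying $d\xi_\lambda=[\xi_\lambda,\alpha_\lambda]$. These form an algebra $\caK$. They are the meromorphic sections of $\caP(\End V)$ with poles only at $0$ and $\infty$. So over $\Ct$ they generate the sheaf of holomorphic matrices commuting with $A_\lambda$ and $B_\lambda$.

The centre $\caZ$ of $\caK$ is a reduced algebra, free of some rank $n'\leq n$ over $\C[\lambda,\lambda^{-1}]$. The sheaf it generates contains $A_\lambda$ and $B_\lambda$, and $n'$ is the generic number of distinct pairs of multipliers. In the spirit of \cite{McI,McIR} we define the \emph{spectral curve} $X$ to be the completion of $\Spec(\caZ)$ by smooth points. The \emph{spectral genus} is $g=\dim H^1(X,\caO_X)$. The normalisation of $X$ is $\Sigma$ with the repetitions removed.

\begin{lem}\label{lem:genus}
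$g\leq m(\End V)$.
\end{lem}
\begin{proof}
Let $X$ have $c$ connected components. The discriminant of the trace form on $\lambda_*\caO_X$ has $-2\deg\lambda_*\caO_X=2(g+n'-c)$ zeroes. Since $X$ is smooth over $0$ and $\infty$, it vanishes to order at most $n'-c$ at each of these. So it has at least $2g$ zeroes in $\Ct$.

Let $(\mu_j,\mu_j')$, $j=1,\ldots,n'$, be the distinct branches of multipliers at $\lambda_0\in\Ct$. The stalk of $\lambda_*\caO_X$ contains $\caO[A+\kappa B]$ for every $\kappa\in\C$. For generic $\kappa$ this subring has the same rank, and so the order of the discriminant is at most
\[
\sum_{j\neq l}\ord\big(\mu_j-\mu_l+\kappa(\mu_j'-\mu_l')\big)
=\sum_{j\neq l}\min\big(\ord(\mu_j/\mu_l-1),\ord(\mu'_j/\mu'_l-1)\big).
\]
These ratios are multipliers of $\End V$. Summing over $\Ct$ and using the real involution gives at most $2m(\End V)$.
\end{proof}

\section{The energy as an area.}\label{sec:area}

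The torus $\C/\Gamma$ has area $T$, so the mean number of preimages of a point under $\eta:\Sigma_+\to\C/\Gamma$ is
\[
\caA=\frac1T\int_{\Sigma_+}|\eta'|^2 .
\]
Here and below, derivatives and area are taken in any local holomorphic coordinate.

\begin{thm}\label{thm:area}
Every unitary loop satisfies $\pi\caA\leq\caE$, with equality if and only if it is semistable.
\end{thm}
\begin{proof}
Constants in this proof may depend on the loop. For a unitary character $\chi$ of $\Gamma$ let $L^2_\chi$ be the space of sections with multiplier $\chi$. If $\chi$ has real exponents $(p_0,q_0)$, put $\eta_\chi=q_0-\tau p_0$. This identifies the characters with $\C/\Gamma$. Let $n(\chi)$ be the number of $\lambda$ in the unit disc at which $D''$ fails to be invertible on $L^2_\chi$, counted with multiplicity in the sense of \cite{GohS}.

Away from a discrete set of $\lambda\in\Ct$, the sections $u$ in \eqref{eq:joint} give a periodic frame depending holomorphically on $\lambda$. In this frame $D''=\bigoplus_j(\partial_{\bar z}+\pi\eta_j(\lambda)/T)$. Its eigenvalues on $L^2_\chi$ are $\pi(\eta_j(\lambda)-\eta_\chi+\gamma)/T$ with $\gamma\in\Gamma$. So for almost every $\chi$ the operator is invertible on the unit circle, and the contribution of $\lambda\neq0$ to $n(\chi)$ is the number of preimages of $\eta_\chi$ in $\Sigma_+$. The contribution of $\lambda=0$ vanishes for almost every $\chi$ in the semistable case, and otherwise is always positive. It therefore suffices to show that the mean of $n(\chi)$ is $\caE/\pi$.

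Write $D''=P+K_\lambda$ with $P=\partial_{\bar z}+c(\chi)$. Choose the constant $c(\chi)$, bounded in $\chi$, so that $P$ is unitarily equivalent to one fixed invertible operator. Then $G_0=P^{-1}$ lies in the third Schatten class, and $n(\chi)$ counts the zeroes of the regularised determinant $\det_3(1+G_0K_\lambda)$ \cite[Ch.~9]{Sim}. With $G=(D'')^{-1}$ and $\dot K=\partial_\lambda K$, its logarithmic derivative is $\Tr(R\dot K)$, where
\[
R=G-G_0+G_0KG_0=(G_0K)^2G_0(1-KG).
\]
For $|\lambda|=1$ the frame above can be chosen unitary. Hence $\|G\|$ is a constant times $\max_j\mathrm{dist}(\eta_\chi,\eta_j(\lambda))^{-1}$, and the trace norm of $R$ is integrable in $(\chi,\lambda)$.

Let $S_\e$ be convolution with a radial mollifier $\sigma_\e$. Then $\Tr(S_\e R\dot K)$ tends to $\Tr(R\dot K)$, with dominated convergence. The function $\Tr(S_\e(G_0-G_0KG_0)\dot K)$ is polynomial in $\lambda$. Writing $\langle\cdot\rangle$ for the mean over $\chi$, we get
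\begin{equation}\label{eq:mean}
\langle n\rangle=\lim_{\e\to0}\frac1{2\pi i}\oint_{|\lambda|=1}\langle\Tr(\dot KS_\e G)\rangle\,d\lambda .
\end{equation}
Fix $|\lambda|=1$, and let $F$ be a unitary parallel frame on $\C$ whose columns $F_j$ are eigenvectors of the holonomy. The sections $T^{-1/2}F_je^{i\kappa\cdot z}$ form an orthonormal eigenbasis for $D''$, with eigenvalues $i\kappa/2$. Here $\kappa$ runs through a coset, depending on $j$ and $\chi$, of a lattice of covolume $4\pi^2/T$. Averaging over $\chi$ turns the sum over $\kappa$ into an integral, and the inverse Fourier transform of $2/i\kappa$ is $1/\pi w$. Therefore
\[
\langle\Tr(\dot KS_\e G)\rangle=-\frac1\pi\int_{z\in M}\int_{w\in\C}\frac{\sigma_\e(w)}{w}\,
\tr\big(\dot K(z)F(z-w)F(z)^{-1}\big).
\]
Write $\alpha_\lambda=\alpha'dz+\alpha''d\bar z$. Then $F(z-w)F(z)^{-1}=1+w\alpha'+\bar w\alpha''+O(|w|^2)$. As $\sigma_\e$ is radial, the expression above tends to $-\frac1\pi\int_M\tr(\dot K\alpha')$, uniformly in $\lambda$. Finally $\dot K=-\sum j\lambda^{j-1}\Phi_j^*$, so \eqref{eq:mean} gives $\langle n\rangle=\caE/\pi$.
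\end{proof}

\section{Counting resonances.}\label{sec:count}

On $(\C/\Z)^2$ put
\[
a=\Im p,\qquad b=\frac{\Im q}{T},\qquad \ell=\frac{\Im(\tau p)}{T},\qquad t=\frac{\Im\eta}{T}.
\]
The last two are only locally defined, and $b=\ell+t$. Let $\|p\|$ be the distance from $p$ to $\Z$. The following lemma is proved in the appendix. Its point is that the constants do not depend on $\tau$.

\begin{lem}\label{lem:test}
There are absolute constants $k_0,\e,C>0$ such that, for every real $k\geq k_0$, there is an upper semicontinuous function $\Theta:(\C/\Z)^2\to[-\infty,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] $\Theta(\bar p,\bar q)=\Theta(p,q)$.
\item[(b)] $\Theta=0$ if $|a|\geq k$ or $|b|\geq7k$.
\item[(c)] $\Theta\leq\e k\log\max(\|p\|,\|q\|)+O(1)$ near the origin.
\item[(d)] $\Theta+2Tt^2+Ca^2$ is subharmonic, or identically $-\infty$, along every holomorphic disc.
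\end{enumerate}
\end{lem}

\begin{thm}\label{thm:count}
Every unitary loop of rank $N$ and order $\nu$ satisfies
\[
m(V)\leq C\big((\nu N\caE)^{1/2}+\nu N\big).
\]
\end{thm}
\begin{proof}
On a component of $\Sigma_+$ where $p$ has no pole, $a$ and $b$ are harmonic and vanish on the boundary. Such a component has constant $p,q$ and contributes nothing, so we discard it. We may then assume $r\geq1$. Note that
\begin{equation}\label{eq:dirichlet}
\int_{\Sigma_+}|\nabla t|^2=\caA/T .
\end{equation}

The map $h=b+ia$ sends $\partial\Sigma_+$ to $0$. Near a pole it is a real shear of $p$ plus a bounded function. So $h:\Sigma_+\to\C\cup\{\infty\}$ has degree $r$. Its Jacobian is
\[
db\wedge da=d\Re p\wedge d\Im p+dt\wedge da ,
\]
whose density is at least $\frac12|p'|^2-\frac12|\nabla t|^2$. Integrate this over $\Omega=\{|a|\leq k,\ |b|\leq7k\}\cap\Sigma_+$. The rectangle has area $28k^2$, so
\begin{equation}\label{eq:degree}
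\int_\Omega|p'|^2\leq56rk^2+\caA/T .
\end{equation}

Now regard $\Theta$ as a function on the closed surface $\Sigma$. By (b) it vanishes near the poles of $p$ and $q$, so it is not identically $-\infty$ on any component. By (d), $\mu=\Delta\Theta$ is a measure with
\[
\mu\geq-4T|\nabla t|^2-2C|p'|^2 .
\]
In particular its negative part does not charge $\partial\Sigma_+$. It has total mass zero, and by (a) it is invariant under the real involution. Hence the positive part of $\mu$ on $\Sigma_+$ has at most twice the mass of the negative part.

By (c), each resonance $x$ is an atom of mass at least $2\pi\e k\min(\ord_xp,\ord_xq)$. On $\Sigma_+$ the measure is supported in $\Omega$. So \eqref{eq:T}, \eqref{eq:dirichlet} and \eqref{eq:degree} give
\[
\pi\e k\,m(V)\leq4\caA+2C(56rk^2+2\caA).
\]
Taking $k=k_0+(\caA/r)^{1/2}$ we find $m(V)\leq C((r\caA)^{1/2}+r)$, with a new constant. It remains to apply lemma \ref{lem:curve} and theorem \ref{thm:area}.
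\end{proof}

Apply this to $\End V$, using \eqref{eq:End} and lemma \ref{lem:genus}.

\begin{cor}\label{cor:genus}
A unitary loop of rank $n$ and order $\nu$ has spectral genus
\[
g\leq C\big((\nu n^3\caE)^{1/2}+\nu n^2\big).
\]
\end{cor}

Theorem \ref{thm:main} is the case $\nu=1$.

\begin{rem}\label{rem:hsl}
H\'elein \& Romon \cite{HelR} associate with an HSL torus in $\CP^2$ or $\CP^1\times\CP^1$ a unitary loop of order two. In it $\Phi_1$ is the differential of the immersion, and $\Phi_2$ is a constant multiple of the $(1,0)$-part of the mean curvature form. The corollary therefore gives $g^2\leq C(1+\mathrm{Area}+\int|H|^2)$. It applies equally to primitive harmonic tori in compact $k$-symmetric spaces.
\end{rem}

\section{Higher flows and Jacobi fields.}

In this section $V$ is a loop of order one, and $\Phi=\Phi_1$. Flatness says that $[\nabla_{\bar z},\Phi]=[\nabla_z,\Phi^*]=0$, and that the two expressions
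\[
J=\nabla_z\nabla_{\bar z}+\Phi^*\Phi=\nabla_{\bar z}\nabla_z+\Phi\Phi^*
\]
agree. Put $\caP=\caP(V)$ and $\caP'=\caP(V^*)$. Both are subbundles of trivial bundles, so they split into line bundles of degree at most zero. Complex conjugation together with $\lambda\mapsto\bar\lambda^{-1}$ interchanges $V$ and $V^*$, so they have the same degree $-\beta$.

If $\sum\psi_j\lambda^j$ is a section of $\caP$ over $\Ct$, then
\[
\nabla_z\psi_j=-\Phi\psi_{j+1},\qquad\nabla_{\bar z}\psi_j=\Phi^*\psi_{j-1},
\]
and hence $J\psi_0=0$. This is the familiar way in which higher flows give Jacobi fields \cite{PinS}. If $\psi_0=0$ then the positive and negative parts of the series are separately parallel. So $\psi\mapsto\psi_0$ induces an injection
\begin{equation}\label{eq:flows}
H^1(\CP^1,\caP(-2))\to\ker J,
\end{equation}
whose domain has dimension $\beta+\rk\caP$. We bound its cokernel by a version of the Penrose transform.

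\begin{prop}\label{prop:kernel}
For a semistable loop of order one and rank $N$, we have $\dim\ker J\leq5m(V)+6N$.
\end{prop}
\begin{proof}
Consider the Koszul complex of $D=(D',D'')$, acting on holomorphic families of smooth sections. Its maps are $u\mapsto(D'u,D''u)$ and $(f,f')\mapsto D''f-D'f'$. Near $\lambda=\infty$ use $\lambda^{-1}D$ instead. Write $m=m(V)$.

\emph{A local model.} Let $|\lambda_0|\leq1$. At $\lambda_0$ the operator $D''$ has compact resolvent; for $\lambda_0=0$ this is where semistability is used. For $\lambda$ near $\lambda_0$, take the Riesz projection of $D''$ for a small circle about $0$. It has finite rank, is holomorphic in $\lambda$ and commutes with $D'$. On its kernel $D''$ is invertible, so that part of the complex is exact. On its range $W$, the operators $D',D''$ are commuting holomorphic matrices. Generically they are diagonalisable, with the eigenvalues \eqref{eq:joint} for the branches on which $\eta(\lambda_0)=0$.

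Let $Y=D'+\kappa D''$ on $W$, with $\kappa$ generic. Let $e(\lambda_0)$ be the order of the product of those eigenvalues of $Y$ which are not identically zero. Each branch contributes $\min(\ord\lambda\vartheta,\ord\eta)$. For $\lambda_0\neq0$ this is its contribution to $m$, and for $\lambda_0=0$ it exceeds that by at most one. Thus
\[
\sum_{|\lambda_0|\leq1}e(\lambda_0)\leq m+N .
\]

The torsion of the first cohomology sheaf lies in the cokernel of $D:W\to W^2$. So its length at $\lambda_0$ is at most the least order of a minor of $D$ of size $\rho=\rk D=\rk Y$. Since $\tr\Lambda^\rho Y$ is a linear combination of such minors, this is at most $e(\lambda_0)$.

Next, integration over $M$ pairs $\caP=\ker Y$ with $\caP'=\ker Y^t$. Let $Q$ be the saturation of the image of $Y$. The determinant of the pairing vanishes to the same order as that of $Q\to W/\ker Y$. This map is a factor of $Y|_Q$, so the order is again at most $e(\lambda_0)$.

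The same estimates hold for $|\lambda_0|\geq1$, by passing to $V^*$. The determinant of the pairing has $2\beta$ zeroes in all. We conclude that $\beta\leq m+N$, and that the torsion has total length at most $2(m+N)$.

\emph{The transform.} For $v\in\ker J$ put
\[
\omega=(-\nabla_zv,\Phi^*v),\qquad\tilde\omega=(\Phi v,\nabla_{\bar z}v).
\]
These are cocycles over $\C$ and over $\CP^1\setminus\{0\}$ respectively, and $\tilde\omega-\lambda\omega=Dv$. Integrating the two components of a cocycle against sections of $\caP'$ kills coboundaries. So $\omega$ gives two global sections of the dual of $\caP'$, both vanishing at $\infty$. Such pairs form a space of dimension $2\beta$.

For generic $\lambda$ the bundle is a sum of flat line bundles, and these integrals determine the cohomology class. When they vanish the class is therefore torsion. Hence, for $v$ in a subspace of codimension at most $2\beta+2(m+N)$, both cocycles are locally exact. Local primitives differ by sections of $\caP$, which has no first cohomology on $\C$ or on $\CP^1\setminus\{0\}$. So $\omega=Du_0$ and $\tilde\omega=\lambda^{-1}Du_\infty$, with $u_0$ and $u_\infty$ holomorphic on these two sets. Then $v+\lambda u_0-\lambda^{-1}u_\infty$ is parallel, and $v$ lies in the image of \eqref{eq:flows}. Altogether
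\[
\dim\ker J\leq3\beta+2(m+N)+N\leq5m+6N .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the bounds in theorem \ref{thm:nullity}]
For $\varphi:M\to U(n)$, with the loop \eqref{eq:uhl}, the pulled back complexified tangent bundle is $\End V$ and $\nabla$ is the Levi-Civita connexion. The curvature is $R(X,Y)=-\frac14\ad[X,Y]$, so the Jacobi operator
\[
v\mapsto\nabla_z\nabla_{\bar z}v+R(v,\varphi_z)\varphi_{\bar z}
\]
is the operator $J$ of the loop $\End V$. Apply proposition \ref{prop:kernel}, theorem \ref{thm:count} and \eqref{eq:End}.

For $G/K$ use the adjoint loop. The Jacobi operator is the restriction of $J$ to the $\fp$-part. Since $\fk=[\fp,\fp]$, the $\fk$-part is a direct summand of the tensor square of the $\fp$-part. So the whole loop is semistable, and the same two results apply.
\end{proof}

\begin{rem}\label{rem:semistable}
The eigenvalues of $\Phi$ are constant, because $\Phi$ is holomorphic. If they are distinct then $V$ is a sum of holomorphic line bundles, with holomorphic projections $\pi_j$. Their degrees are proportional to $\int\tr(\pi_j[\Phi,\Phi^*])=0$, so $V$ and $\End V$ are semistable. Holomorphic maps to $S^2$ show that some hypothesis is needed in theorem \ref{thm:nullity}.
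\end{rem}

\section{Tori of small energy.}

We now prove theorem \ref{thm:examples}. Tori of large spectral genus have been obtained before by opening nodes \cite{EKT,Car}. To keep the energy small we let the conformal class degenerate at the same time, taking $\tau=iT$ with $T\to\infty$.

\subsection{The curves.}
Let $S$ be the set of triples $s=(l,l',w)$ of integers with $1\leq l,l'\leq n$, $l\neq l'$ and $1\leq w\leq k$. Choose integers $c_1,\ldots,c_n$ with sum zero such that the numbers $(c_l-c_{l'})/w$, $s\in S$, are distinct and non-zero. This only requires us to avoid finitely many hyperplanes.

Take $n$ copies of the $\zeta$-sphere. For each $s$, join the sheets $l$ and $l'$ near a point $\zeta_s\neq0$ by the neck
\[
\zeta-\zeta_s=u_1+u_2,\qquad u_1u_2=t_s,
\]
where $u_1$ is the coordinate on sheet $l$. Do the same with $n$ copies of a $\zeta^*$-sphere, using the conjugate parameters. Then join the $l$-th $\zeta$-sphere to the $l$-th $\zeta^*$-sphere at infinity by $\zeta\zeta^*=T^2$. We obtain a smooth connected real curve $\Sigma$ on which $\lambda=\zeta/T=T/\zeta^*$ has degree $n$. There are $4|S|$ simple branch points, so the genus is
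\[
2|S|-n+1=(n-1)(2nk-1).
\]

These curves belong to a holomorphic family, with the $t_s$ and $T^{-2}$ among its parameters, whose central fibre is a nodal curve with rational components. A differential of the second kind is uniquely determined by its principal parts and its periods around the necks. These can be prescribed freely, provided the periods sum to zero on each sphere. As a section of the relative dualising sheaf, the differential depends holomorphically on the parameters \cite[Ch.~III]{Fay}, \cite{Mas}. In particular, on a neck it has the form $f(u_1,u_2)\,du_1/u_1$ with $f$ holomorphic in all variables.

Given $a_1,\ldots,a_n\in\C$ we define three such differentials, all of them real. The differentials $dp$ and $dQ$ have zero neck periods, and their principal parts on the $l$-th pair of spheres are those of
\[
p^0_l=a_l/\zeta+\bar a_l/\zeta^*,\qquad Q^0_l=ia_l/\zeta-i\bar a_l/\zeta^* .
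\]
The differential $\omega$ is holomorphic. It has period $-1$ around the neck $s=(l,l',w)$ on sheet $l$, and period zero around the necks at infinity. This is consistent because $S$ is symmetric in $l,l'$. Put $dq=T\,dQ+\omega$. Then $d\eta=dq-iT\,dp$ has no poles on $\Sigma_+$.

\subsection{The periods.}
Set $t_s=\exp(-2\pi Tw-2\pi iv_s)$, and let $(a_l,\zeta_s,v_s)$ vary in a compact set on which the $\zeta_s$ are distinct and non-zero. Let $\delta_l$ be the upper half of the unit circle on sheet $l$, from $\lambda=1$ to $\lambda=-1$. Let $\gamma_s$ run from $\lambda=1$ on sheet $l$, through the neck $s$, to $\lambda=1$ on sheet $l'$.

When all $t_s=0$ the primitives of $dp$ and $dQ$ are exactly $p^0_l$ and $Q^0_l$. The corrections are exponentially small in $T$, and on the unit circle $\omega=O(1/T)\,d\lambda$. So, uniformly as $T\to\infty$,
\begin{align*}
T\int_{\delta_l}dp&=-4\Re a_l+o(1), &\int_{\delta_l}dq&=4\Im a_l+o(1),\\
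\int_{\gamma_s}dp&=\frac{a_l-a_{l'}}{\zeta_s}+o(1), &\int_{\gamma_s}d\eta&=-iTw+v_s+R_s+o(1).
\end{align*}
In the last formula the neck contributes $-\frac1{2\pi i}\log t_s=-iTw+v_s$, and the finite part $R_s$ is a continuous function of the $a_l$ and $\zeta_{s'}$ alone. We impose
\begin{equation}\label{eq:periods}
\int_{\delta_l}dp=0,\qquad\int_{\delta_l}dq=4c_l,\qquad\int_{\gamma_s}dp=w,\qquad\int_{\gamma_s}d\eta=-iTw .
\end{equation}
The first two equations are real, so there are as many equations as unknowns. The limiting system is triangular, with solution
\[
a_l=ic_l,\qquad\zeta_s=i(c_l-c_{l'})/w,\qquad v_s=-R_s,
\]
and it is given by a local homeomorphism near this point. By Brouwer degree, \eqref{eq:periods} has a nearby solution for all large $T$.

For this solution $\int_{\gamma_s}dq=0$. The neck loops and the paths $\gamma_s,\delta_l$ generate the homology of $\Sigma_+$ relative to the points over $\lambda=\pm1$. Thus $p$ and $q$ are well defined with values in $\C/\Z$. They vanish over $\lambda=\pm1$ and are real on the boundary. The neck $s$ contributes $\frac1{2\pi}\log|t_s|^{-1}+O(1)=Tw+O(1)$ to $\int|\eta'|^2$, and the rest of $\Sigma_+$ contributes $O(1)$. Hence
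\begin{equation}\label{eq:limit}
\caA\to\sum_{s\in S}w=\tfrac12n(n-1)k(k+1)\qquad\text{as }T\to\infty .
\end{equation}

\subsection{Reconstruction of the map.}
We use Symes' method \cite{BurP}. The ring $\caR$ of functions holomorphic near $\Sigma_+$ is free of rank $n$ over the corresponding ring for the closed disc. By the Iwasawa decomposition \cite[Ch.~8]{PreS} it has a basis which, over each point of the circle, is orthonormal for the sum over the sheets. Multiplication in this basis represents functions on $\partial\Sigma_+$ by matrix loops. Units of $\caR$ give loops in $\Lambda^+GL_n(\C)$, and functions of modulus one give unitary loops.

Choose $\theta\in\lambda^{-1}\caR$ with the same poles as $2\pi ip$, so that their difference is holomorphic. Factorise
\[
\exp(z\theta)=F(z)H(z),
\]
where $F$ is a unitary loop equal to $I$ at $\lambda=1$ and $H\in\Lambda^+GL_n(\C)$. Then $F^{-1}dF=H\theta H^{-1}dz-dH\,H^{-1}$. This forces $F^{-1}dF$ to have the form \eqref{eq:uhl}, so $\varphi=F|_{\lambda=-1}$ is harmonic.

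The functions $h_1=e^{\theta-2\pi ip}$ and $h_\tau=e^{\tau\theta-2\pi iq}$ are units of $\caR$. By uniqueness of the factorisation,
\[
F(z+1)=e^{2\pi ip}F(z),\qquad F(z+\tau)=e^{2\pi iq}F(z),\qquad H(z+\gamma)=H(z)h_\gamma
\]
for $\gamma=1,\tau$. Since $p=q=0$ over $\lambda=-1$, the map $\varphi$ is doubly periodic.

Put $a_*=\sum a_l$. The traces of $dp$ and $dq$ over the sheets are the differentials of $(a_*\lambda^{-1}+\bar a_*\lambda)/T$ and $i(a_*\lambda^{-1}-\bar a_*\lambda)$. Summing the first two equations of \eqref{eq:periods} gives $a_*=0$. So $\tr\theta$ has no pole and $\det\varphi=1$.

The holonomies are multiplication by $e^{-2\pi ip}$ and $e^{-2\pi iq}$. These separate the sheets generically because the $a_l$ are distinct. Their commutant contains $\caR$, which is integrally closed, and so the spectral curve is $\Sigma$ itself. At $\lambda=0$ the matrix $H$ is a holomorphic frame with constant multipliers, so the loop is semistable. Theorem \ref{thm:area} gives $E=8\pi\caA$, and theorem \ref{thm:examples} follows from \eqref{eq:limit}.\qed

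\begin{rem}
These tori also prove the optimality claimed in theorem \ref{thm:nullity}. For them $\caP(\End V)$ is a subsheaf of $\lambda_*\caO_\Sigma$ of full rank. So $\beta\geq g$, and $\nul(\varphi)\geq g$ by \eqref{eq:flows}. Take such a $\varphi$ in $SU(2)$, with $E\leq Cg^2$. The direct sum of $j$ copies of $\varphi$ is a semistable harmonic torus in $U(2j)$, with energy $jE$ and nullity at least $j^2g$.
\end{rem}

\appendix

\section{The test function.}

Here we prove lemma \ref{lem:test}. Throughout, $k\geq k_0$, where $k_0$ is a large absolute constant.

Fix a smooth even function $\phi:\R\to[0,1]$ equal to $1$ on $[-2,2]$ and to $0$ outside $[-3,3]$. Fix a smooth even convex function $w$ with $w(y)=|y|$ for $|y|\geq1$ and $w''>0$ on $(-1,1)$. For a small absolute constant $\e\in(0,1)$ the function
\[
u(p)=w(\Im p)+\e\,\phi(8\|p\|)\log\|p\|
\]
is subharmonic on $\C/\Z$. Define
\[
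v(p)=u(p)-k\,w(\Im p/k),\qquad j(q)=u(q)-|\Im q|,\qquad\varrho(p)=\phi(8\|p\|)\|p\|.
\]
Convexity gives $w(y)\leq kw(y/k)$. Hence
\begin{gather*}
-k-\log^+(1/\|p\|)\leq v\leq0,\qquad|\nabla v|\leq C(1+1/\|p\|),\qquad\Delta v\geq-C/k,\\
j\leq1,\qquad0\leq\varrho\leq1,\qquad\Delta\varrho\geq1/\|p\|-C .
\end{gather*}
Also $v=0$ for $|\Im p|\geq k$, and $j=0$ for $|\Im q|\geq1$. Near the origin $v\leq\e\log\|p\|$ and $j\leq1+\e\log\|q\|$.

With the convention $0\cdot(-\infty)=0$, put
\[
U(s,p)=k\,\phi(s/k)\,v(p)+L\,\phi(s/2k)\,\varrho(p),\qquad s\in\R .
\]
Let $\sigma(p)$ be a real affine function with $|\nabla\sigma|\leq2$, and substitute $s=\sigma(p)$. The Laplacian of the first term is at least $-C(1+1/\|p\|)$. It is supported where $|\sigma|\leq3k$, and there $\phi(\sigma/2k)=1$. So we can fix the absolute constant $L$ so that
\begin{equation}\label{eq:U}
\Delta\,U(\sigma(p),p)\geq\frac{6\,\phi(\sigma(p)/2k)}{\|p\|}-C .
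\end{equation}
Note that $U\leq L$, and that $U=0$ if $|s|\geq6k$ or $|a|\geq k$. The test function is
\[
\Theta=\sup_{s\geq0}\Theta_s,\qquad\Theta_s=U(s,p)+2(s-k)_+\,j(q)-T(|b|-s)^2 .
\]
The function $\Theta_s$ is upper semicontinuous in $(s,p,q)$, and tends to $-\infty$ locally uniformly as $s\to\infty$. So the supremum is attained and is upper semicontinuous. Property (a) is clear.

\emph{Property (b).} If $|b|\geq7k$ then $j=0$ and $\Theta_{|b|}=0$. Moreover $\Theta_s\leq0$ for $s\geq6k$, and $\Theta_s\leq L-Tk^2<0$ for $s\leq6k$. If $|a|\geq k$ then $U=0$, and the claim is clear where $j=0$. Where $j\neq0$ we have $|b|\leq1/T<2$. Then $\Theta_{|b|}=0$, while $\Theta_s\leq0$ for $s\leq k$ and $\Theta_s\leq2s-T(s-2)^2<0$ for $s>k$.

\emph{Property (c).} Let $\delta=\max(\|p\|,\|q\|)$ be so small that $1+\e\log\delta<0$. For $s\leq2k$ we have $\Theta_s\leq\e k\log\delta+L$. For $s\geq2k$ we have $\Theta_s\leq L+2k(1+\e\log\delta)$.

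\emph{Property (d).} Take a holomorphic disc, a point $x_0$ of it at which $\Theta$ is finite, and a maximiser $s_0$ at $x_0$. We will find a function $\Psi\leq\Theta$ near $x_0$, equal to $\Theta$ at $x_0$, with
\begin{equation}\label{eq:Psi}
\Delta\Psi\geq-4T|\nabla t|^2-C|p'|^2 .
\end{equation}
The local sub-mean value inequality then gives (d). By \eqref{eq:T}, $|\nabla\ell|^2\leq\frac43|p'|^2$.

Suppose first that $s_0<k$, or that $|\Im q|>1$ at $x_0$. Then the term involving $j$ vanishes for all nearby values of $(s,q)$. Put $\sigma=\pm s_0+\ell-\ell(x_0)$, where $\pm$ is the sign of $b(x_0)$, and let
\[
\Psi=U(\sigma,p)-T(b-\sigma)^2\leq\Theta_{|\sigma|}.
\]
Equality with $\Theta$ holds at $x_0$. Since $b-\sigma$ differs from $t$ by a constant, \eqref{eq:Psi} follows from \eqref{eq:U}.

Suppose now that $s_0\geq k$ and $|\Im q|\leq1$ at $x_0$, so that $|b|<2$ there. If $s_0>4k$ then
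\[
\Theta_{s_0}-\Theta_{3k}\leq(s_0-3k)\big(2-T(s_0+3k-4)\big)<0,
\]
which is impossible. So $s_0\leq4k$ and $\phi(s_0/2k)=1$.

We claim that $\|p\|<1/T$ at $x_0$. If not, then $|v|\leq k+T$. The difference $U(s_0,p)-U(0,p)$ vanishes for $s_0\leq2k$. Otherwise it is at most $k(k+T)\leq s_0^2/4+Ts_0/2$. As $\Theta_{|b|}=U(0,p)$, we get
\[
\Theta_{s_0}-\Theta_{|b|}\leq s_0^2/4+Ts_0/2+2s_0-T(s_0-2)^2<0
\]
by \eqref{eq:T}, which is again impossible.

In this case we keep $s$ fixed and take
\[
\Psi=\Theta_{s_0}=U(s_0,p)+2(s_0-k)\,u(q)+2k|\Im q|-Tb^2-Ts_0^2 .
\]
The second and third terms are subharmonic. Near $x_0$ we have $1/\|p\|>T$, so \eqref{eq:U} gives
\[
\Delta\Psi\geq(6T-C)|p'|^2-2T|\nabla b|^2 .
\]
Finally $|\nabla b|^2\leq2|\nabla t|^2+\frac83|p'|^2$, and \eqref{eq:Psi} follows.\qed

\begin{thebibliography}{44}

\bibitem{Ati} M F Atiyah, \textit{Vector bundles over an elliptic curve.} Proc.\ London Math.\ Soc.\ 7 (1957), 414--452.

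\bibitem{BFPP} F E Burstall, D Ferus, F Pedit \& U Pinkall, \textit{Harmonic tori in symmetric spaces and commuting Hamiltonian systems on loop algebras.} Ann.\ of Math.\ 138 (1993), 173--212.

\bibitem{BurP} F E Burstall \& F Pedit, \textit{Harmonic maps via Adler--Kostant--Symes theory.} Harmonic maps and integrable systems, 221--272, Vieweg (1994).

\bibitem{Car} E Carberry, \textit{Minimal tori in $S^3$.} Pacific J.\ Math.\ 233 (2007), 41--69.

\bibitem{Dem} J-P Demailly, \textit{Singular Hermitian metrics on positive line bundles.} Lecture Notes in Math.\ 1507, 87--104, Springer (1992).

\bibitem{EjiM} N Ejiri \& M Micallef, \textit{Comparison between second variation of area and second variation of energy of a minimal surface.} Adv.\ Calc.\ Var.\ 1 (2008), 223--239.

\bibitem{EKT} N M Ercolani, H Kn\"orrer \& E Trubowitz, \textit{Hyperelliptic curves that generate constant mean curvature tori in $\R^3$.} Progr.\ Math.\ 115, 81--114, Birkh\"auser (1993).

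\bibitem{Fay} J D Fay, \textit{Theta functions on Riemann surfaces.} Lecture Notes in Math.\ 352, Springer (1973).

\bibitem{FLPP} D Ferus, K Leschke, F Pedit \& U Pinkall, \textit{Quaternionic holomorphic geometry: Pl\"ucker formula, Dirac eigenvalue estimates and energy estimates of harmonic 2-tori.} Invent.\ Math.\ 146 (2001), 507--593.

\bibitem{GohS} I C Gohberg \& E I Sigal, \textit{An operator generalization of the logarithmic residue theorem and the theorem of Rouch\'e.} Math.\ USSR Sb.\ 13 (1971), 603--625.

\bibitem{GriS} P G Grinevich \& M U Schmidt, \textit{Conformal invariant functionals of immersions of tori into $\R^3$.} J.\ Geom.\ Phys.\ 26 (1998), 51--78.

\bibitem{Has} M Haskins, \textit{The geometric complexity of special Lagrangian $T^2$-cones.} Invent.\ Math.\ 157 (2004), 11--70.

\bibitem{HelR} F H\'elein \& P Romon, \textit{Hamiltonian stationary Lagrangian surfaces in Hermitian symmetric spaces.} Contemp.\ Math.\ 308, 161--178, Amer.\ Math.\ Soc.\ (2002).

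\bibitem{Hit} N J Hitchin, \textit{Harmonic maps from a 2-torus to the 3-sphere.} J.\ Differential Geom.\ 31 (1990), 627--710.

\bibitem{Mas} H Masur, \textit{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space.} Duke Math.\ J.\ 43 (1976), 623--635.

\bibitem{McI} I McIntosh, \textit{Harmonic tori and their spectral data.} Adv.\ Studies Pure Math.\ 51 (2008), arXiv math/0407248.

\bibitem{McIR} I McIntosh \& P Romon, \textit{The spectral data for Hamiltonian stationary Lagrangian tori in $\R^4$.} Differential Geom.\ Appl.\ 29 (2011), 125--146.

\bibitem{PinS} U Pinkall \& I Sterling, \textit{On the classification of constant mean curvature tori.} Ann.\ of Math.\ 130 (1989), 407--451.

\bibitem{PreS} A Pressley \& G Segal, \textit{Loop groups.} Oxford University Press (1986).

\bibitem{Qui} D Quillen, \textit{Determinants of Cauchy--Riemann operators over a Riemann surface.} Funct.\ Anal.\ Appl.\ 19 (1985), 31--34.

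\bibitem{Sim} B Simon, \textit{Trace ideals and their applications.} Second edition, Amer.\ Math.\ Soc.\ (2005).

\bibitem{TreV} A Treibich \& J-L Verdier, \textit{Solitons elliptiques.} The Grothendieck Festschrift III, 437--480, Birkh\"auser (1990).

\bibitem{Uhl} K Uhlenbeck, \textit{Harmonic maps into Lie groups (classical solutions of the chiral model).} J.\ Differential Geom.\ 30 (1989), 1--50.

\end{thebibliography}
\end{document}
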